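# Groups of growth exp(t^α) for every α > 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct groups of intermediate growth that grow more slowly than the first Grigorchuk group, whose growth exponent α₀ ≈ 0.7674 was the smallest known. Every pair 3/4 ≤ α ≤ β ≤ 1 occurs as the lower and upper growth exponents of a finitely generated group. Every nondecreasing subadditive function above t^{3/4+ε} is, up to a bounded factor, the logarithm of the growth function of a group.

## 1. Introduction

For a finitely generated group $G$, let $v_G(t)$ be the **logarithm** of the number of elements in the ball of radius $t$. This function is nondecreasing and subadditive on the integers. A change of generators changes it by a bounded factor. Put
$$\underline\alpha(G)=\liminf_{t\to\infty}\frac{\log v_G(t)}{\log t},\qquad \overline\alpha(G)=\limsup_{t\to\infty}\frac{\log v_G(t)}{\log t}.$$
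We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

### Previous results

The first Grigorchuk group [Gr1] has $\underline\alpha=\overline\alpha=\alpha_0\approx0.7674$. The upper bound is due to Bartholdi [Ba] and the lower bound to Erschler and Zheng [EZ]. Above this exponent, the following is known.

- Brieussel [Br] realized every pair $\alpha_0\le\alpha\le\beta\le1$ as $(\underline\alpha,\overline\alpha)$.
- Bartholdi and Erschler [BE1, BE2] realized $e^{f}$, up to the usual equivalence, whenever $f(2t)\le 2f(t)\le f(2^{1/\alpha_0}t)$ for large $t$. Kassabov and Pak [KP] obtained wider oscillations.
- Zheng [Zh, Theorem 1.4] obtained $v_G\asymp f$ for every sublinear, nondecreasing, subadditive $f\ge t^{\alpha_0}$.

All these results stop at $\alpha_0$. Whether a group of intermediate growth can have lower exponent less than $\alpha_0$ is stated as an open problem in [Zh]. Grigorchuk [Gr2], writing in November 2026, still records this as the smallest known intermediate growth.

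### New results

**Theorem 1.** For every $\varepsilon>0$ there is an infinite torsion group $G$, generated by a finite automaton, with $v_G(t)=O(t^{3/4+\varepsilon})$.

Such a group is not virtually nilpotent, so it has intermediate growth by Gromov's theorem [Gro]. This solves the problem above.

**Theorem 2.** Let $f:\{1,2,\dots\}\to[1,\infty)$ be nondecreasing and subadditive.

(a) If $f(t)\ge t^{3/4+\varepsilon}$ for some $\varepsilon>0$ and all large $t$, there is a finitely generated residually finite group with $v_G\asymp f$.

(b) If $f(t)\ge t^{3/4}$ for all large $t$, there is a finitely generated residually finite group with $v_G(t)=f(t)\,t^{o(1)}$.

**Corollary 3.** For all $3/4\le\alpha\le\beta\le1$ there is a finitely generated group with $\underline\alpha(G)=\alpha$ and $\overline\alpha(G)=\beta$. For every $\alpha\in(3/4,1]$ there is a group whose growth function is equivalent to $\exp(t^\alpha)$.

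*Proof.* Let $\varphi$ be continuous and piecewise linear on $[0,\infty)$, with $\varphi(0)=0$ and with slopes alternately $\alpha$ and $\beta$ on intervals of rapidly increasing length. Put $f(t)=e^{\varphi(\log t)}$. Then $f$ increases and $f(t)/t$ does not, so $f$ is subadditive. Apply Theorem 2(b). For the second claim, apply Theorem 2(a) to $t^\alpha$. ∎

We do not claim that $3/4$ is optimal, and we do not decide Grigorchuk's Gap Conjecture, whose threshold is $1/2$.

### Method and credits

We bound growth by counting traverses of linear Schreier graphs, following Nekrashevych [Ne] and Bartholdi–Nekrashevych–Zheng [BNZ]. The behaviour of traverses under restriction and double covers, including averaging over the covers, appears in [BNZ]. Lower bounds from lamps come from [BE1]. Diagonal products, and their control by traverse counts, follow [KP, Zh].

The main new ingredient is Proposition 5. A path of length $L$ built by random doublings is traversed by any fixed word at expected rate $O(1/L)$. If about $L^2$ independent such paths are joined in series, nearly the same bound holds for all words at once. The resulting path has size about $L^3$ and rate about $1/L$, which gives the exponent $3/(3+1)$. A second new ingredient, in Section 5, gives matching lower bounds without knowledge of the true rate.

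## 2. Segments and traverses

For a finite $\mathbb F_2$-vector space $B$, let $F(B)$ be the free product of two copies of $B$. A *letter of type* $i\in\{0,1\}$ is an element $b_i$ of copy $i$. We allow $b=0$, so there are $2|B|$ letters. The length of a word $w$ is $|w|$, and $|g|$ is the least length of a word representing $g\in F(B)$.

A *$B$-marked group* is a quotient of $F(B)$, generated by the images of the letters. Subadditivity gives, for real $t,T\ge1$,
$$v_G(t)\ge\tfrac13\min(t/T,1)\,v_G(T).\tag{1}$$
The *diagonal product* $G$ of $B$-marked groups $G_i$ is the image of $F(B)$ in $\prod G_i$. It satisfies $\sup_i v_{G_i}\le v_G\le\sum_i v_{G_i}$. It is residually finite if all $G_i$ are finite.

A *segment* $\Gamma$ over $B$ is a path with vertices $1,\dots,y$, where $y\ge2$. Its edges alternate between types 0 and 1, and each edge is labelled by a nonzero linear form $e:B\to\mathbb F_2$. The letter $b_i$ swaps the endpoints of every edge of type $i$ with $e(b)=1$ and fixes all other vertices. This defines a transitive right action of $F(B)$.

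Place a particle at each vertex and apply a word $w=w_1w_2\cdots$. At time $t$, particle $x$ is at $xw_1\cdots w_t$. A *traverse* is a particle together with a time interval $[s,t]$ in which it goes from one end of $\Gamma$ to the other, visiting neither end in between. Let $N_x(w)$ be the number of traverses of particle $x$, and let $N_\Gamma(w)=\sum_xN_x(w)$. The *resistance* of $\Gamma$ is
$$\rho(\Gamma)=\inf\{|w|/N_\Gamma(w):N_\Gamma(w)>0\}.$$
At most two traverses end at any given time, and some word of length $y-1$ has a traverse. Hence $1/2\le\rho(\Gamma)\le y-1$.

**Lemma 4.** Let $\Gamma$ have $y$ vertices and resistance $\rho$.

(a) Each time step lies in at most $y$ traverses, and
$$N_\Gamma(u)+N_\Gamma(u')\le N_\Gamma(uu')\le N_\Gamma(u)+N_\Gamma(u')+y.$$

(b) For every $n\ge1$ some word $w$ of length $n$ has $N_\Gamma(w)\ge n/(2\rho)-y$.

(c) If $\Sigma$ is a subpath of $\Gamma$, its traverses are exactly the pieces of trajectories in $\Gamma$ that run from one end of $\Sigma$ to the other through its interior. In particular $N_\Gamma\le N_\Sigma$.

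(d) If $\Gamma'$ extends $\Gamma$ by two vertices $y+1,y+2$, then $\rho(\Gamma')\le\rho+4$.

*Proof.* (a) Traverses of one particle share no time step. Every vertex is occupied at every time, so the traverses lying within a subword are exactly the traverses of that subword. At most $y$ traverses straddle a given cut.

(b) Take a nonempty $u$ with $N_\Gamma(u)\ge|u|/(2\rho)$. Cut $u^n$ into $|u|$ blocks of length $n$ and apply (a).

(c) Such pieces of trajectories depend only on the edges of $\Sigma$. Every traverse of $\Gamma$ contains one.

(d) Let $u$ be a word of length 2 taking $y$ to $y+2$. Given $w$, for each traverse of $\Gamma$ insert $uu^{-1}$ at the time when that traverse is at $y$. The insertions act trivially, and each traverse of $\Gamma$ extends to a passage between $1$ and $y+2$. The new word has length $|w|+4N_\Gamma(w)$ and at least $N_\Gamma(w)$ traverses of $\Gamma'$. ∎

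Call a segment *standard* if $y$ is odd and its first edge has type 1. Then letters of type 0 fix the vertex $1$, and letters of type 1 fix the vertex $y$.

## 3. A short segment of large resistance

**Proposition 5.** Let $m\ge2$ be a power of two and let $|B|=m$. There is a standard segment $\Lambda$ over $B$ with $m8^m+1$ vertices and
$$\rho(\Lambda)\ge\frac{2^m}{141\,m}.$$

*Proof.* **Step 1: random doubling.** Let $\Gamma$ be a segment with $y$ vertices whose first and last edges have type 1. Form $\Gamma^e$ from two copies of $\Gamma$ by joining their last vertices with an edge of type 0 and label $e$. Its first and last edges again have type 1. We claim that if $e$ is a uniformly random nonzero form, then for each fixed word $w$,
$$\mathbb E\,N_{\Gamma^e}(w)\le\frac{m}{2(m-1)}\,N_\Gamma(w).\tag{2}$$

The folding map $\Gamma^e\to\Gamma$ is equivariant. It sends a traverse of $\Gamma^e$ to an *excursion* in $\Gamma$, meaning a piece of trajectory from $1$ to $1$ that visits $y$ and does not visit $1$ in between. Each excursion contains two traverses of $\Gamma$, so there are at most $N_\Gamma(w)/2$ excursions.

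Given an excursion, let $b\in B$ be the sum of the letters of type 0 applied while the particle is at $y$. This vector does not depend on $e$. The excursion has two lifts to $\Gamma^e$, and they are traverses exactly when $e(b)=1$. That event has probability $0$ if $b=0$ and $m/(2(m-1))$ otherwise. This proves (2).

Start with a single edge of type 1, for which $N(w)\le2|w|$. Double it $m-1$ times with independent labels. The result is a random segment $\Gamma$ with $L=2^m$ vertices. For every word $w$,
$$\mathbb E\,N_\Gamma(w)\le\frac{4|w|}{L}\Big(1+\frac1{m-1}\Big)^{m-1}\le\frac{11|w|}{L}.\tag{3}$$

**Step 2: one sample for all words.** For an integer $\tau\ge1$ and a word $u$ of length $3\tau$, let $Z_\tau(\Gamma,u)$ count the traverses $[s,t]$ with
$$0\le s<\tau,\qquad \tau\le t-s<2\tau.$$
All of them contain the step $[\tau-1,\tau]$, so $Z_\tau\le L$. By (3), $\mathbb EZ_\tau\le33\tau/L$. Since $\exp(z)\le1+2z$ on $[0,1]$,
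$$\mathbb E\exp(Z_\tau/L)\le\exp(66\tau/L^2).$$
Take $K=mL^2$ independent samples $\Gamma_1,\dots,\Gamma_K$. Markov's inequality gives
$$\mathbb P\Big(\sum_{i=1}^K Z_\tau(\Gamma_i,u)>70m\tau L\Big)\le\exp(66m\tau-70m\tau)=\exp(-4m\tau).$$
There are $(2m)^{3\tau}\le\exp(3m\tau)$ words of length $3\tau$, and $\sum_{\tau\ge1}\exp(-m\tau)<1$. We can therefore fix the $\Gamma_i$ so that
$$\sum_{i=1}^K Z_\tau(\Gamma_i,u)\le70m\tau L=\frac{70K\tau}{L}\qquad\text{for all }\tau\text{ and all }u\text{ of length }3\tau.\tag{4}$$

**Step 3: summing over durations.** Let $w$ be any word. A traverse with duration in $[\tau,2\tau)$ starts no later than time $|w|-\tau$. So it starts in one of the first $\lfloor|w|/\tau\rfloor$ intervals $[j\tau,(j+1)\tau)$, $j\ge0$. Apply (4) to the subword of length $3\tau$ starting at time $j\tau$, padded with zero letters if necessary. The segments $\Gamma_i$ then have at most $70K|w|/L$ such traverses in total.

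The $2m$ values $\tau=1,2,4,\dots,L^2/2$ cover all durations less than $L^2$. In each $\Gamma_i$ the durations of all traverses sum to at most $L|w|$, so at most $|w|/L$ traverses have duration $L^2$ or more. Hence
$$\frac1K\sum_{i=1}^K N_{\Gamma_i}(w)\le\frac{(140m+1)|w|}{L}.$$

Join $\Gamma_1,\dots,\Gamma_K$ and one final vertex in series, using edges of type 0 with arbitrary nonzero labels. The result $\Lambda$ is standard and has $KL+1$ vertices. By Lemma 4(c),
$$N_\Lambda(w)\le\min_iN_{\Gamma_i}(w)\le141m|w|/L.\qquad∎$$

## 4. Recursions and the proof of Theorem 1

Let $F,F'$ be groups of the form $F(\cdot)$. A *recursion* from $F$ to $F'$ of *size* $V=|X|<\infty$ is a homomorphism
$$\psi:F\to (F')^X\rtimes\operatorname{Sym}(X),\qquad g\mapsto((g_x)_{x\in X},\pi_g),$$
with $|g_x|\le|g|$ for all $g$ and $x$. Here $(gh)_x=g_xh_{xg}$. We call $g_x$ the *load* collected by particle $x$.

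Recursions compose, by applying the second to the loads of the first, and their sizes multiply. For a quotient $Q$ of $F'$, let $\psi^*Q$ be the image of $F$ in $Q^X\rtimes\operatorname{Sym}(X)$. Counting the permutation, then the lengths of the loads, then their images in $Q$, gives
$$v_{\psi^*Q}(t)\le V\log(V(t+1))+\max_{|g|\le t}\sum_{x}v_Q(|g_x|).\tag{5}$$

A standard segment $\Gamma$ with $y$ vertices defines a recursion $\psi_\Gamma$ from $F(B)$ to itself. Letters move particles as before. In addition, a letter of type 0 is appended to the load of the particle at $1$, and a letter of type 1 to the load of the particle at $y$. This is a homomorphism because each letter fixes the corresponding end.

The traverses of particle $x$ separate the rest of its trajectory into $N_x(w)+1$ *phases*. Nothing is collected during a traverse, and the letters collected in one phase all have the same type. So if $w$ represents $g$,
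$$|g_x|\le N_x(w)+1,\qquad\text{and hence}\qquad\sum_x|g_x|\le\frac{|g|}{\rho(\Gamma)}+y.\tag{6}$$

Given a linear surjection $A\to B$, we may pull back the labels and regard $\Gamma$ as a segment over $A$. This does not change its resistance.

For standard segments $\Gamma,\Sigma$ with $y,z$ vertices, define $\Gamma\circ\Sigma$ on $\Gamma\times\Sigma$ as follows. Replace each vertex of $\Sigma$ by a copy of $\Gamma$. An edge of $\Sigma$ keeps its type and label. It joins the vertices $1$ of the two copies if it has type 0, and their vertices $y$ if it has type 1. The result is a standard segment with ends $(1,1)$ and $(y,z)$. Checking on letters shows that $\psi_{\Gamma\circ\Sigma}$ is $\psi_\Gamma$ followed by $\psi_\Sigma$.

**Lemma 6.** $\rho(\Gamma\circ\Sigma)\ge\rho(\Gamma)\rho(\Sigma)$.

*Proof.* Fix $w$ and a particle $x$ of $\Gamma$, and let $r=N_x(w)$. If $r=0$, no particle $(x,\sigma)$ has a traverse. Otherwise let $\beta_0,\dots,\beta_r$ be the products of the letters collected by $x$ in its phases. Each $\beta_j$ is a single letter.

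If $(x,\sigma)$ visits $(1,1)$ in phase $j$, then $\sigma\beta_0\cdots\beta_j=1$, because the letters collected in that phase fix $1$. The same holds for the other end. So $(x,\sigma)$ has no more traverses than the particle $\sigma\beta_0$ of $\Sigma$ has under $\beta_1\cdots\beta_r$. Summing over $\sigma$ gives at most $r/\rho(\Sigma)$. Now sum over $x$. ∎

**Notation through Section 6.** Fix a power of two $m\ge16$, and take $B$ and $\Lambda$ from Proposition 5. Put
$$D=m8^m+1,\qquad\rho_*=\frac{2^m}{141m}>1,\qquad\gamma=\gamma_m=\frac{\log D}{\log(D\rho_*)}.$$
Then $3/4<\gamma_m<1$ and $\gamma_m\to3/4$. For example, $\gamma_{256}<0.764<\alpha_0$.

Let $\Lambda_n=\Lambda\circ\cdots\circ\Lambda$ with $n$ factors, and let $\rho_n=\rho(\Lambda_n)$. Then $\Lambda_n$ has $D^n$ vertices, and $\rho_*^n\le\rho_n\le D^n$. Positive constants $c,C$ may change from line to line. Unless stated otherwise, they depend only on $m$.

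**Lemma 7.** Let $A\to B$ be a linear surjection and let $t\ge1$. Let $j\ge1$ be least with $D^j\ge t^\gamma$. The ball of radius $t$ in $F(A)$ has at most $\exp(Ct^\gamma\log(t+2))$ images under $\psi_{\Lambda_j}$, where $C$ depends on $m$ and $A$.

*Proof.* We have $D^j\le Dt^\gamma$ and $\rho_j\ge D^{j(1-\gamma)/\gamma}\ge t^{1-\gamma}$. By (6) the loads have total length at most $(D+1)t^\gamma$. Apply (5) with $Q=F(A)$, for which $v_Q(s)\le s\log(2|A|)$. ∎

**Proof of Theorem 1.** Let $G$ be the image of $F(B)$ in its action on the rooted tree with levels $\Lambda_n=\Lambda^n$. The letters are the states of a finite automaton generating $G$. The group is infinite because it is transitive on every level. For any $j$, the action of $g$ is determined by $\psi_{\Lambda_j}(g)$. So Lemma 7 gives $v_G(t)\le Ct^\gamma\log(t+2)$, which is the required bound when $m$ is large.

We show by induction on $|g|$ that each $g\in F(B)$ has finite order in $G$. This is clear for letters. Let $x$ lie in a cycle of $g$ on $\Lambda$ of length $p$, and put $h=(g^p)_x$. The loads of $g^{pk}$ at the $p$ points of this cycle are conjugates of $h^k$ by elements independent of $k$. By (6),
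$$\lim_{k\to\infty}|h^k|/k\le|g|/\rho_*<|g|.$$
By cyclic reduction in the free product, $h$ is conjugate either to a letter or to an element whose length equals this limit. So $h$ has finite order in $G$. This holds for every $x$, so some power of $g$ fixes $\Lambda$ and has all its loads trivial in $G$. That power is trivial in $G$. ∎

## 5. Spreading traverses over the particles

Lower bounds on growth need traverses by many different particles, whereas resistance only counts their total number. This section relates the two.

Say that a segment with $y$ vertices *mixes at cost $S$* if there is a random word $U$ with $\mathbb E|U|\le S$ such that, for all vertices $x,x'$,
$$\mathbb P(xU=x')\ge\frac1{2y},\qquad\mathbb P(N_x(U)\ge1)\ge\frac12.$$

**Lemma 8.** Suppose $\Gamma$ has $y$ vertices and consists of $d\ge1$ disjoint copies of a segment $\Sigma$, in either orientation, joined by $d-1$ edges. Then $\Gamma$ mixes at cost $Cd^2y\,\rho(\Sigma)\log^3y$, with $C$ absolute.

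*Proof.* Write $\rho=\rho(\Sigma)$ and choose $n=2^h\in[4y\rho,8y\rho)$. Then $2\le h\le C\log y$. By Lemma 4(b), some word $w$ of length $n$ has $N_\Sigma(w)\ge n/(4\rho)$. For each of the $2n-1$ dyadic intervals $I\subset[0,n]$, let $w_I$ be the corresponding subword.

Define a random *move* to be:

- the empty word, with probability $1/2$;
- a uniformly random letter, with probability $1/4$;
- $w_I$ or $w_I^{-1}$, with $I$ and the sign uniform, with probability $1/4$.

Its expected length is at most $h$. Its transition matrix $P$ on $\Gamma$ is symmetric and positive semidefinite. For $\varphi:\Gamma\to\mathbb R$,
$$\mathcal E(\varphi):=\langle\varphi,(1-P)\varphi\rangle\ge\frac1{16n}\sum_I\sum_x\big(\varphi(xw_I)-\varphi(x)\big)^2.$$

We use the dyadic argument of Rademacher and Menshov. Let $\omega$ be the oscillation, maximum minus minimum, of $\varphi$ on one copy of $\Sigma$. Each traverse of this copy visits all its vertices, so $\varphi$ changes by $\pm\omega$ over some subinterval of the traverse. That subinterval splits into at most $2h$ dyadic intervals. By Cauchy–Schwarz, their squared increments sum to at least $\omega^2/(2h)$. Different traverses use different pairs (particle, interval). Hence
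$$\mathcal E(\varphi)\ge\frac1{16n}\cdot\frac n{4\rho}\cdot\frac{\omega^2}{2h}=\frac{\omega^2}{128\rho h}.$$

For adjacent vertices $x,x'$ we have $P(x,x')\ge1/16$, so $\mathcal E(\varphi)\ge(\varphi(x)-\varphi(x'))^2/16$. Thus the oscillation of $\varphi$ on all of $\Gamma$ is at most $2d\sqrt{128\rho h\,\mathcal E(\varphi)}$. If $\varphi$ has mean zero or vanishes at some vertex, it follows that
$$\mathcal E(\varphi)\ge\lambda\|\varphi\|_2^2,\qquad\lambda=\frac1{512\,d^2y\rho h}.$$
So $P$ has norm at most $1-\lambda$ on functions of mean zero. The matrix obtained from $P$ by deleting the row and column of any one vertex also has norm at most $1-\lambda$.

Let $U$ be a product of $J=\lceil\lambda^{-1}\log(4y)\rceil$ independent moves. Then $|P^J(x,x')-1/y|\le1/(4y)$. A given particle avoids a given vertex with probability at most $\sqrt y\,(1-\lambda)^J\le1/4$, so it visits both ends with probability at least $1/2$. Finally, $\mathbb E|U|\le Jh$. ∎

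For an integer $q\ge1$, let $T(q)$ be the least length of a word under which at least half of the particles have at least $q$ traverses each. Put
$$N^{(q)}(w)=\sum_x\min(N_x(w),q).$$

**Lemma 9.** Suppose $\Gamma$ has $y$ vertices, has resistance $\rho$, and mixes at cost $S$. Then:

(a) $N^{(q)}(w)\,T(q)\le34\,yq\,(|w|+S)$ for every word $w$;

(b) $yq\rho/2\le T(q)\le136\,qS$;

(c) if $q\ge y^2$, then $T(q)\le Cyq\rho$, with $C$ absolute.

*Proof.* (a) Assume $N=N^{(q)}(w)>0$, and let $J=\lceil16yq/N\rceil\le17yq/N$. Consider
$$W=U_1wU_2w\cdots U_Jw,$$
where the $U_i$ are independent copies of $U$. Fix a particle. Let $x_i$ be its position just after $U_i$, and put $Z_i=\min(N_{x_i}(w),q)/q\in[0,1]$.

Given $U_1,\dots,U_{i-1}$, the expectation of $Z_i$ is at least $N/(2yq)$. Since $\exp(-z)\le1-z/2$ on $[0,1]$,
$$\mathbb E\exp\Big(-\sum_iZ_i\Big)\le\exp\Big(-\frac{JN}{4yq}\Big)\le\exp(-4).$$
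If the particle has fewer than $q$ traverses, then $\sum Z_i<1$. This has probability at most $\exp(-3)<1/8$. So, with probability at least $3/4$, at least half of the particles have $q$ or more traverses. With probability at least $1/2$ we have $|W|\le2J(|w|+S)$. Some outcome has both properties.

(b) The lower bound follows from the definition of $\rho$. For the upper bound, apply (a) to $w=U$ and take expectations, using $\mathbb EN^{(q)}(U)\ge y/2$.

(c) By Lemma 8 with $d=1$, we may take $S\le Cy^2\rho\le Cq\rho$. By Lemma 4(b), some word $w$ of length $\lceil4q\rho\rceil$ has $N_\Gamma(w)\ge q$, and hence $N^{(q)}(w)\ge q$. Apply (a). ∎

## 6. Prescribed growth: proof of Theorem 2(a)

Let $H$ be an $A$-marked group, and let $\Gamma$ be a standard segment with $y$ vertices over a space $B'$. Regard both as defined over $A\times B'$ through the two projections, and put
$$H\wr\Gamma=\psi_\Gamma^*H.$$
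In this $(A\times B')$-marked group, the first coordinate of a letter changes the loads and the second moves the particles. We have
$$v_{H\wr\Gamma}(5T(q))\ge\frac y2\,v_H(q).\tag{7}$$
To see this, take a word realizing $T(q)$, with all first coordinates zero. At each of its $T(q)+1$ times insert two letters $(a,0)_0(a',0)_1$, which move nothing. A particle with $q$ traverses makes $q+1$ alternating visits to the ends, so it can be given any load of length at most $q$. Each inserted letter affects only one particle, so these loads can be chosen independently.

We will build finite groups whose logarithmic growth is close to $\min(t/R,M)$. The next lemma does this with a crude polynomial error. Proposition 11 then improves the error.

**Lemma 10.** For all real $r,\ell\ge1$ there is a finite $(\mathbb F_2^2\times B)$-marked group $H$ with
$$v_H(r\ell)\ge c\ell,\qquad v_H(t)\le C\min(t/r,\ell)+Cr^C\quad(t\ge0).$$

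*Proof.* Mark $\mathbb Z/2$ by $\mathbb F_2$, sending both nonzero letters to the generator. Let $\Delta_q$ be the standard segment over $\mathbb F_2$ with $2q+1$ vertices, and let $H_q=(\mathbb Z/2)\wr\Delta_q$. The permutations of $\Delta_q$ form a dihedral group, so $\log|H_q|\le Cq$. The product of its two generating reflections is a $(2q+1)$-cycle. Therefore the $2^q$ words
$$(a_1,1)_0(0,1)_1\cdots(a_q,1)_0(0,1)_1\qquad(a_i\in\mathbb F_2)$$
are distinct in $H_q$. Hence $v_{H_q}(q)\ge(q/2)\log2$.

Let $n\ge1$ be least with $\rho_*^n\ge r$. Let $\Sigma$ be the shortest standard initial subpath of $\Lambda_n$ with resistance at least $r$. It has $z\le Cr^C$ vertices. Also $\rho(\Sigma)\le5r$, by Lemma 4(d) if $z>3$ and trivially if $z=3$. Put
$$q=\max(\lceil\ell/z\rceil,z^2),\qquad H=H_q\wr\Sigma.$$

By (7) and Lemma 9(c), $v_H(Czqr)\ge czq$. Since $zq\ge\ell$, inequality (1) gives $v_H(r\ell)\ge c\ell$.

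By (5), (6) and the bound $v_{H_q}(s)\le s\log8$,
$$v_H(t)\le z\log(z(t+1))+C(t/r+z).$$
We use the elementary inequality
$$z\log(z(t+1))\le t/r+z\log(z^2r)\qquad(z,r\ge1),\tag{8}$$
which follows from $t+1\le zr(1+t/(zr))$. It gives $v_H(t)\le Ct/r+Cr^C$. Finally,
$$\log|H|\le Czq+z\log z\le C\ell+Cr^C.\qquad∎$$

From now on let $A=\mathbb F_2^2\times B\times B$. For $R\ge1$, let $n(R)$ be the least $n\ge1$ with $n^3\rho_n\ge R$.

**Proposition 11.** Let $R,M\ge1$ and $n=n(R)$. There is a finite $A$-marked group $Q(R,M)$ of the form $H\wr\Lambda_n$ such that, for all $t\ge1$,
$$c\min(t/R,M)\le v_{Q(R,M)}(t)\le C\min(t/R,M)+Cn^CD^n.$$

*Proof.* Put $y=D^n$. If $n\ge2$, then $\Lambda_n$ consists of $D$ copies of $\Lambda_{n-1}$, and $(n-1)^3\rho_{n-1}<R$. By Lemma 8, $\Lambda_n$ mixes at a cost $S\le CyR$. This also holds for $n=1$, where the cost is a constant. Since $\rho_n\ge R/n^3$, Lemma 9(b) gives a constant $C_1\ge1$ such that
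$$\frac{qyR}{2n^3}\le T(q)\le C_1qyR\qquad\text{for all }q.$$

Let $\ell=\lceil M/y\rceil$, and let $q$ be least with $T(q)>C_1\ell yR$. Then $q>\ell$ and $q-1\le2C_1n^3\ell$. So $r=q/\ell$ lies in $[1,Cn^3]$. Take $H$ from Lemma 10 for these $r$ and $\ell$, and let $Q=H\wr\Lambda_n$.

*Lower bound.* By (7) and the minimality of $q\ge2$,
$$v_Q(5C_1\ell yR)\ge\frac y2v_H(q-1)\ge\frac y4v_H(q)\ge cy\ell.$$
Now use (1) and $y\ell\ge M$.

*Upper bound.* Let $|w|\le t$. By Lemma 9(a) and the choice of $q$,
$$\frac{N^{(q)}(w)}r\le\frac{34yq(t+S)}{rC_1\ell yR}\le C\Big(\frac tR+y\Big).$$
Lemma 10 therefore gives
$$\sum_xv_H(N_x(w)+1)\le C\,\frac{N^{(q)}(w)}r+Cn^Cy\le C\,\frac tR+Cn^Cy.$$
By (5), (6), (8) and $R\le n^3y$, we obtain $v_Q(t)\le Ct/R+Cn^Cy$. Since $y\ell\le M+y$, we also have
$$\log|Q|\le y\log|H|+y\log y\le CM+Cn^Cy.\qquad∎$$

**Proposition 12.** Let $(R_i,M_i)$ be a finite or infinite sequence with $R_i,M_i\ge1$ and $R_{i+1}\ge2R_i$. Put $f_i(t)=\min(t/R_i,M_i)$. The diagonal product $G$ of the groups $Q(R_i,M_i)$ satisfies, for $t\ge1$,
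$$c\max_if_i(t)\le v_G(t)\le C\sum_if_i(t)+Ct^\gamma\log^C(t+2).$$
The constants depend only on $m$.

*Proof.* The lower bound is immediate. For the upper bound, take $j$ as in Lemma 7. The element $\psi_{\Lambda_j}(g)$ determines the images of $g$ in all factors with $n(R_i)\ge j$. These factors together contribute at most $Ct^\gamma\log(t+2)$.

The other factors have $R_i\le j^3D^j$, so there are at most $Cj$ of them. Each contributes at most $Cf_i(t)+Cj^CD^j$. Finally, $D^j\le Dt^\gamma$ and $j\le C\log(t+2)$. ∎

The next approximation is standard; compare [Zh, Section 10].

**Lemma 13.** Let $f$ be positive, nondecreasing and subadditive, with $f(t)\to\infty$ and $f(t)/t\to0$. There is an infinite sequence $(R_i,M_i)$ as in Proposition 12 with $\max_if_i\asymp\sum_if_i\asymp f$ on the positive integers.

*Proof.* Normalize $f(1)=1$. Replace $f(t)$ by $t\min_{s\le t}f(s)/s$. This function is nondecreasing, and by subadditivity it lies between $f/2$ and $f$. Now $f(t)$ and $R(t)=t/f(t)$ are both nondecreasing and unbounded.

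Let $t_1=1$, and let $t_{i+1}$ be least with $f(t_{i+1})\ge2f(t_i)$ and $R(t_{i+1})\ge2R(t_i)$. Put $M_i=f(t_i)$ and $R_i=R(t_i)$. For $t_i\le t<t_{i+1}$,
$$\sum_kf_k(t)\le2M_i+2t/R_{i+1}\le4f(t).$$
For the lower bound, minimality of $t_{i+1}$ leaves two cases. If $f(t_{i+1}-1)<2M_i$, then $f_i(t)=M_i\ge f(t)/2$. Otherwise $R(t_{i+1}-1)<2R_i$. Then $R_{i+1}<4R_i$, and $f_{i+1}(t)=t/R_{i+1}\ge f(t)/4$. ∎

**Proof of Theorem 2(a).** If $f(t)/t\not\to0$, subadditivity gives $f\asymp t$, and a free group of rank two works. Otherwise choose $m$ with $\gamma_m<3/4+\varepsilon$, and combine Lemma 13 with Proposition 12. The error term is $O(f(t))$. ∎

## 7. The endpoint: proof of Theorem 2(b)

We let $m$ tend to infinity while keeping a fixed finite generating set. As before, we may assume $f(t)/t\to0$. Take $R_i,M_i,f_i$ from Lemma 13.

For $k\ge4$, carry out the preceding construction with $m=2^k$. Write $A^{(k)}$ for the space $A$, which has dimension $2k+2$, and put $F_k=F(A^{(k)})$. Let $\psi_k$ be the recursion $\psi_\Lambda$ from $F_k$ to itself, and let $D_k$ be its size. By (6) it satisfies
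$$\sum_x|g_x|\le\eta_k|g|+D_k,\qquad\text{where }\eta_k=1/\rho_*<1\text{ and }\frac{\log\eta_k}{\log D_k}\to-\frac13.$$
Choose $a_k\in(\gamma_{2^k},1)$ with $a_k\to3/4$. There is $C_k\ge1$ such that every group given by Proposition 12 for $m=2^k$ satisfies
$$v(s)\le C_k\Big(\sum_if_i(s)+s^{a_k}\Big)\qquad(s=0,1,2,\dots),\tag{9}$$
where the sum runs over the indices used in that group.

**Increasing the rank.** We define a recursion $\iota_k$ from $F_k$ to $F_{k+1}$ of size 7. Glue two copies $X_0,X_1$ of $\mathbb F_2^2$ at zero. Fix a linear surjection $p:A^{(k)}\to\mathbb F_2^2$, and linear maps $\mu,\mu':A^{(k)}\to A^{(k+1)}$ whose images together span $A^{(k+1)}$.

The letter $b_i$ translates $X_i$ by $p(b)$ and fixes the three other points. At two designated points among those three, its loads are $\mu(b)_i$ and $\mu'(b)_i$. Its other loads are trivial. This is a homomorphism, and $\sum_x|g_x|\le2|g|$.

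Call a recursion *full* if, for some $x$, the map $g\mapsto g_x$ sends the stabilizer of $x$ onto the target group. Both $\psi_k$ and $\iota_k$ are full. Indeed, a particle collects nothing at a step where it moves, so it can be taken to any point, loaded there, and brought back. Composites of full recursions are full.

If $\Psi$ is full, lifting each letter to the stabilizer gives an integer $K$, depending only on $\Psi$, with $v_{\Psi^*Q}(Kt)\ge v_Q(t)$. Hence, for every $Q$ and every integer $t$,
$$v_{\Psi^*Q}(t)\ge v_Q(t)/K.\tag{10}$$

**The tower.** Choose integers $n_k\ge k\log(C_{k+1}D_{k+1})$. Consider the sequence consisting of $n_4$ copies of $\psi_4$, then $\iota_4$, then $n_5$ copies of $\psi_5$, then $\iota_5$, and so on.

For the composite of an initial part of this sequence, let $V$ be its size. Let $\eta$ be the product of a factor $\eta_k$ for each $\psi_k$ and a factor 2 for each $\iota_k$. By induction,
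$$\sum_x|g_x|\le\eta|g|+2V.\tag{11}$$
The number of $\iota$'s used is $o(\log V)$, so $\eta=V^{-1/3+o(1)}$ along the sequence. By the choice of $n_k$, the next composite has size $V^{1+o(1)}$.

For $k\ge5$, let $\Psi_k$ be the composite ending with $\iota_{k-1}$. It is a full recursion from $F_4$ to $F_k$. Its size $V_k$ satisfies $C_k=V_k^{o(1)}$.

**The group.** Given integers $i_5<i_6<\cdots$, let $G_k$ be the finite group of Proposition 12 for $m=2^k$ and the indices $i_k\le i<i_{k+1}$. Put $P_k=\Psi_k^*G_k$, a finite quotient of $F_4$. By (10), $v_{P_k}\ge c_kf_i$ for these indices, where $c_k>0$ does not depend on the choice of $i_5,i_6,\dots$. Choose these integers so that
$$R_{i_k}\ge\max(V_k,1/c_k)^k.$$
Let $G$ be the diagonal product of the $P_k$. It is finitely generated and residually finite.

**Lower bound.** Given $t$, choose $i$ maximizing $f_i(t)$, so that $f_i(t)\asymp f(t)$. As $t\to\infty$ we have $i\to\infty$. So the index $k$ with $i_k\le i<i_{k+1}$ also tends to infinity. For large $t$ we have $f_i(t)\ge1$, hence $R_i\le t$ and $c_k\ge t^{-1/k}$. Thus $v_G(t)\ge f(t)\,t^{-o(1)}$.

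**Upper bound.** Let $\Psi$ be the first composite in the tower of size at least $t^{3/4}$. Its size is $t^{3/4+o(1)}$. By (11), the loads of an element of length at most $t$ have total length at most $t^{3/4+o(1)}$. The target of $\Psi$ has $2^{O(\log t)}$ letters. So, by (5), the ball of radius $t$ has at most $\exp(t^{3/4+o(1)})$ images under $\Psi$. These determine its images in all $P_k$ with $V_k\ge t^{3/4}$.

There remain $O(\log t)$ factors, those with $V_k<t^{3/4}$. Fix $\delta\in(0,1)$. For all but finitely many $k$,
$$C_k\le V_k^\delta,\qquad\eta(\Psi_k)\le V_k^{-1/3+\delta},\qquad a_k\le\tfrac34+\delta,\qquad 2/k\le\delta.$$
The exceptional $P_k$ are finite, so together they contribute a bounded amount.

Consider any other remaining $k$, and write $V=V_k$. Since $V\le V^{-1/3}t$, inequality (11) gives $\sum_x|g_x|\le3V^{-1/3+\delta}t$ whenever $|g|\le t$. By concavity and $a_k\ge3/4$,
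$$\sum_x|g_x|^{a_k}\le V\big(3V^{-4/3+\delta}t\big)^{a_k}\le3V^\delta t^{a_k}.$$
Put $\sigma_k=\sum_{i_k\le i<i_{k+1}}f_i(t)$. By (5) and (9),
$$v_{P_k}(t)\le V\log(V(t+1))+C_kV\sigma_k+3t^{3/4+3\delta}.$$
We bound the middle term in two cases.

- If $t\ge V^k$, then $C_kV\le V^2\le t^\delta$, and $\sigma_k=O(f(t))$.
- If $t<V^k$, then $\sigma_k\le2t/R_{i_k}\le2$, so $C_kV\sigma_k\le2t^{3/4+\delta}$.

Summing over $k$ and using $f(t)\ge t^{3/4}$ gives $v_G(t)\le f(t)\,t^{3\delta+o(1)}$. Since $\delta$ is arbitrary, Theorem 2(b) follows. ∎

## References

[Ba] L. Bartholdi, *The growth of Grigorchuk's torsion group*, Int. Math. Res. Not. (1998).

[BE1] L. Bartholdi, A. Erschler, *Growth of permutational extensions*, Invent. Math. 189 (2012); arXiv:1011.5266.

[BE2] L. Bartholdi, A. Erschler, *Groups of given intermediate word growth*, Ann. Inst. Fourier 64 (2014); arXiv:1110.3650.

[BNZ] L. Bartholdi, V. Nekrashevych, T. Zheng, *Growth of groups with linear Schreier graphs*, arXiv:2205.01792.

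[Br] J. Brieussel, *Growth behaviors in the range $e^{r^\alpha}$*, arXiv:1107.1632.

[EZ] A. Erschler, T. Zheng, *Growth of periodic Grigorchuk groups*, Invent. Math. 219 (2020); arXiv:1802.09077.

[Gr1] R. Grigorchuk, *Degrees of growth of finitely generated groups and the theory of invariant means*, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

[Gr2] R. Grigorchuk, *On the reduction of GAP Conjecture to certain classes of groups and around*, arXiv:2611.16279.

[Gro] M. Gromov, *Groups of polynomial growth and expanding maps*, Publ. Math. IHÉS 53 (1981).

[KP] M. Kassabov, I. Pak, *Groups of oscillating intermediate growth*, Ann. of Math. 177 (2013); arXiv:1108.0262.

[Ne] V. Nekrashevych, *Palindromic subshifts and simple periodic groups of intermediate growth*, Ann. of Math. 187 (2018).

[Zh] T. Zheng, *On FC-central extensions of groups of intermediate growth*, arXiv:2001.07814.
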